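# Exponentially many solutions of the Lin–Ni–Takagi problem in every domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singularly perturbed subcritical Neumann problem has at least $\exp(c\varepsilon^{-N})$ positive solutions in every smooth bounded domain of dimension $N\ge2$. The solutions are uniformly separated, even modulo the symmetries of the domain. For separated solutions the order of the exponent is optimal.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge2$, be a smooth bounded domain. Let $p>1$, with $p<\frac{N+2}{N-2}$ if $N\ge3$. We ask how many solutions the problem

$$\varepsilon^2\Delta v-v+v^p=0,\quad v>0\ \text{ in }\Omega,\qquad \partial_\nu v=0\ \text{ on }\partial\Omega \tag{1}$$

has when $\varepsilon$ is small.

**Known results.** Lin, Ni and Takagi [LNT] proved that all solutions are bounded uniformly in $\varepsilon$. Ni and Takagi [NT] located the peak of the least energy solution. Grossi and Neves [GN] counted the single-peak solutions at certain degenerate critical points of the mean curvature. Gui and Wei [GW] found solutions with any fixed numbers of interior and boundary peaks.

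Lin, Ni and Wei [LNW] found a solution with $k$ interior peaks for each $k\le c(\varepsilon|\log\varepsilon|)^{-N}$. Ao, Wei and Zeng [AWZ] reached the optimal range $k\le c\varepsilon^{-N}$. This gives $c\varepsilon^{-N}$ solutions, which is the best lower bound I know for a general domain.

**New results.** A symmetric domain has continua of congruent solutions, so we count only solutions that are visibly different. Let $\mathcal N_\alpha(\varepsilon)$ be the largest size of a family of solutions of (1) such that $\|v-v'\circ\Theta\|_\infty\ge\alpha$ for any two members and every isometry $\Theta$ of $\Omega$.

**Theorem 1.** *There are $c,\varepsilon_0>0$, depending only on $\Omega$ and $p$, such that for all $0<\varepsilon<\varepsilon_0$ and $0<\alpha\le\frac12$,*

$$\exp(c\,\varepsilon^{-N})\le\mathcal N_\alpha(\varepsilon)\le\exp(C_\alpha\,\varepsilon^{-N}).$$

No symmetry, convexity or nondegeneracy is assumed, and no small values of $\varepsilon$ are excluded. As a consequence, the autonomous equation in $\mathbb R^N$ has positive spatial entropy.

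**Corollary 2.** *There are $M,c>0$ such that, for every $R\ge1$, the equation $\Delta v-v+v^p=0$ has at least $\exp(cR^N)$ entire solutions $0\le v\le M$ at mutual distance at least $\frac18$ in $L^\infty([0,R]^N)$.*

**Method.** We fill the domain with a balanced network of mesh size comparable to $\varepsilon$, and put a chain of spikes on each edge. The parity of the number of spikes on an edge stores one bit. Chains on finite networks were used in [M, AMW, AMPW], and [AMPW] also replaces vertices by small subnetworks.

Our network has about $\varepsilon^{-N}$ edges, which creates two new difficulties. First, it must be fitted to an arbitrary boundary with uniform rigidity (Section 3). Second, changing a bit creates a strain decaying like $|x|^{-N}$, which is not summable. Section 6 selects exponentially many bit patterns whose strains cancel at every scale.

**Conventions.** We fix first the constants of the network, then a small $\kappa$, then a large $\ell$, and finally a small $\varepsilon$. Constants $c,C$ do not depend on $\kappa,\ell,\varepsilon$. Constants $C_\ell$ may depend on $\kappa$ and $\ell$. We rescale (1) to $\Delta v-v+g(v)=0$ in $\Omega_\varepsilon=\Omega/\varepsilon$, where $g(v)=v_+^p$.

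## 2. Forces between spikes

Let $U$ be the radial ground state in $\mathbb R^N$. We use these standard facts (see [K, NT]):

- $U(0)>1$.
- $(-1)^kU^{(k)}(r)\sim A_0r^{-(N-1)/2}e^{-r}$ for $0\le k\le3$.
- The bounded kernel of $\Delta-1+g'(U)$ is spanned by the $\partial_jU$.

For a finite set $Y=\{q_i\}$ put $U_i=U(\cdot-q_i)$, $W=\sum U_i$, $d=\operatorname{dist}(\cdot,Y)$ and $r_{ij}=|q_i-q_j|$. Put $Z_i=(\chi\nabla U)(\cdot-q_i)$, where $\chi$ is a radial cutoff supported in the unit ball.

**Lemma 2.1.** *For $\sigma\in(0,1)$ there are $\vartheta,C>0$ with the following property. Work in $\mathbb R^N$, or in $\Omega_\varepsilon$ with $\varepsilon<\vartheta$. Suppose the points of $Y$ are at distance at least $1/\vartheta$ from each other and from the boundary, and $\|V-g'(U(d))\|_\infty\le\vartheta$. Then for bounded data the problem*

$$\Delta\phi-\phi+V\phi=f+\sum c_i\cdot Z_i,\qquad\partial_\nu\phi=f',\qquad\int\phi Z_i=f_i$$

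*has a unique bounded solution $(\phi,c)$. If $\log\varpi$ is $\sigma$-Lipschitz, $|f|,|f'|\le\varpi$ and $|f_i|\le\varpi(q_i)$, then $|\phi|\le C\varpi$ and $|c_i|\le C\varpi(q_i)$.*

*Proof.* We may assume $\inf\varpi>0$, by adding a constant that is later sent to zero. Testing with $Z_i$ bounds $c_i$ by $\phi$ and the data.

If the bound on $\phi$ fails as $\vartheta\to0$, normalize $\sup|\phi|/\varpi=1$ and pass to the limit around an almost maximal point. The limit is nonzero and is $O(e^{\sigma|x|})$. It cannot solve $\Delta\phi=\phi$ in $\mathbb R^N$ or in a Neumann half-space. So it solves $\Delta\phi-\phi+g'(U)\phi=c\cdot Z$ with $\int\phi Z=0$. Iterating the Green representation shows that it is bounded. Testing with $\nabla U$ gives $c=0$, and then $\phi=0$, a contradiction.

Existence follows from the Fredholm alternative for $V=g'(U(d))$, and in general by the continuity method. ∎

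Fix $\beta,K_0>0$. Call $Y$ *admissible* if each pair satisfies either $|r_{ij}-\ell|\le K_0$ or $r_{ij}\ge(1+\beta)\ell$. Pairs of the first kind are *bonds*, written $i\sim j$.

Call $Y$ and $Y'$ *$(t,s)$-close at $y$* if there is a bijection $q_k\mapsto q_k'$ between subsets containing all their points in $B(y,s)$, such that

$$|q_k-q_k'|\le\min\{te^{\gamma|q_k-y|},\ 1+\tfrac12|q_k-y|\}.$$

Here $\gamma$ is the constant of the next lemma.

**Lemma 2.2.** *There are $\gamma>0$ and a function $\Psi$ with the following properties. As $\ell\to\infty$, $\Psi(\ell+t)/\Psi(\ell)$ is bounded in $C^2_{\rm loc}$ and tends to $e^{-t}$ in $C^1_{\rm loc}$. For large $\ell$ and admissible $Y$, the problem*

$$\Delta v-v+g(v)=\sum c_i\cdot Z_i\ \text{ in }\mathbb R^N,\qquad\int(v-W)Z_i=0$$

*has a unique solution with $\|v-W\|_{C^1}\le e^{-\gamma\ell}$. With $P(y)=\frac{\Psi(|y|)}{\Psi(\ell)}\frac y{|y|}$, we have*

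$$\mathfrak F_i:=-\frac1{\Psi(\ell)}\int(c_i\cdot Z_i)\nabla v=\sum_{j\sim i}P(q_j-q_i)+\sum_{j\ne i}E_{ij}, \tag{2}$$

*where $E_{ij}=-E_{ji}$ and $|E_{ij}|\le e^{-2\gamma r_{ij}}$. The construction commutes with isometries. If two admissible sets are $(t,s)$-close at $q_i$, then for matched $i,j$,*

$$|E_{ij}-E'_{ij}|\le e^{-\gamma r_{ij}}(t+e^{-\gamma s}). \tag{3}$$

*If they are $(t,s)$-close at $y$, then $|\nabla v(y)-\nabla v'(y)|\le C(t+e^{-\gamma s})$.*

The map $c_i\mapsto\int(c_i\cdot Z_i)\nabla v$ is close to a fixed positive multiple of the identity. Hence $\mathfrak F_i=0$ if and only if $c_i=0$.

*Proof. Step 1: the correction.* Let $\sigma\in(\frac12,1)$. Below, $\mu\in(0,\frac1{50})$ depends only on $p$. Treating $d<\ell/4$ and $d\ge\ell/4$ separately gives $|g(W)-\sum g(U_i)|\le Ce^{-\mu\ell-\sigma d}$. Lemma 2.1 and the contraction principle give $\phi=v-W$ with

$$|\phi|+|\nabla\phi|\le Ce^{-\mu\ell-\sigma d},\qquad|\partial_{q_k}\phi|+|\nabla\partial_{q_k}\phi|\le Ce^{-\mu\ell-\sigma d-(|x-q_k|-d)/4}. \tag{4}$$

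Corresponding bounds hold for the $c_i$.

To obtain the second estimate, differentiate the problem. Its data become $(g'(v)-g'(U_k))\nabla U_k$, $c_k\cdot\nabla Z_k$ and $\int\phi\nabla Z_k$. The factor $g'(v)-g'(U_k)$ is exponentially small in $\ell$, except within $\ell/4$ of another spike. There $|x-q_k|-d\ge\ell/2-C$, which provides the required smallness.

We also need the effect of deleting a subset $Y_0$. Apply Lemma 2.1 to the difference of the two solutions, moving the terms located near $Y_0$ to the right side. This shows that $v$, $\nabla v$ and the $c_i$ change by $O(e^{-\operatorname{dist}(\cdot,Y_0)/2})$.

*Step 2: pair fluxes.* Put

$$T=\nabla v\otimes\nabla v-\Big(\tfrac12|\nabla v|^2+\tfrac12v^2-\tfrac{v_+^{p+1}}{p+1}\Big)I,\qquad\chi_i=\frac{e^{-|x-q_i|^2}}{\sum_ke^{-|x-q_k|^2}}.$$

Then $\operatorname{div}T=\sum(c_k\cdot Z_k)\nabla v$ and $\nabla\chi_i=2\sum_j\chi_i\chi_j(q_i-q_j)$. Therefore $\Psi(\ell)\mathfrak F_i=\sum_j\Phi_{ij}$, with the antisymmetric fluxes

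$$\Phi_{ij}=-2\int\chi_i\chi_j\,T\,(q_j-q_i)+\int(\chi_i\,c_j\cdot Z_j-\chi_j\,c_i\cdot Z_i)\nabla v.$$

The second integral is $O(e^{-r_{ij}^2/2})$.

Evaluate the first term for two points $\pm\frac r2e_1$, with $v$ replaced by $W$. Define $\Psi(r)$ to be its component along $q_j-q_i$. In this case $\chi_1\chi_2=(2\cosh rx_1)^{-2}$, and $T_{11}\sim-2U_1U_2$ near the midpoint. The substitution $x=(t/r,\sqrt r\,y')$ and dominated convergence give $\Psi(r)\sim cr^{-(N-1)/2}e^{-r}$ with $c>0$. Differentiating after the substitution $x_1=t/r$ gives $|\Psi'|+|\Psi''|\le C\Psi$. The claims about $\Psi$ follow from the Arzelà–Ascoli theorem.

*Step 3: errors.* Let $E_{ij}$ be $\Phi_{ij}/\Psi(\ell)$, minus $P(q_j-q_i)$ if $i\sim j$. Put $r_+=\max(|x-q_i|,|x-q_j|)\ge r_{ij}/2$. Since $\chi_i\chi_j\le e^{d^2-r_+^2}$,

$$\chi_i\chi_j|T|\le C\chi_i\chi_je^{-2\sigma d}\le Ce^{-2\sigma r_+}.$$

Choose $\sigma$ with $\sigma(1+\beta/2)>1$ and $\sigma+\mu>1$. Then non-bonds contribute terms exponentially smaller than $\Psi(\ell)$. For a bond, so does the region $r_+>0.55\ell$.

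In the remaining region every other spike is at distance at least $0.6\ell$. So there $v-U_i-U_j$ and its gradient are $O(e^{-\mu\ell-\sigma d})$, and the other spikes change $\chi_i\chi_j$ by a relative amount $O(e^{-c\ell^2})$.

By (4), the same estimates apply to derivatives in $q_k$, with an additional factor that decays exponentially in $|x-q_k|-d$. Thus, for some small $\gamma_1>0$,

$$|E_{ij}|+\sum_ke^{\gamma_1|q_k-q_i|}|\partial_{q_k}E_{ij}|\le e^{-\gamma_1r_{ij}}. \tag{5}$$

*Step 4: comparison.* Take $\gamma=\gamma_1/200$. The case $t\ge1$ is immediate. Otherwise decrease $s$ until $te^{\gamma s}\le1$, which at most doubles $t+e^{-\gamma s}$. If $s\le50r_{ij}$, then (3) follows from the size bound in (5).

If $s>50r_{ij}$, keep only the points of $Y\cap B(q_i,s)$ and their partners. By Steps 1 and 3 this costs $O(e^{2\ell-s/8})$. Interpolate linearly between the two remaining sets. The intermediate sets are admissible with constants $\beta/2$ and $K_0+2$, so (5) gives (3). The estimate for $\nabla v$ follows in the same way from Step 1. ∎

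## 3. A balanced network in an arbitrary domain

### 3.1 Junctions

Chains of spikes must meet at angles greater than $60^\circ$, since otherwise unwanted bonds appear. This motivates the following definitions.

A *star* is a finite family of nonzero vectors with sum zero. A *junction* for a star is a finite, connected, embedded straight-line graph with positive tensions on its edges, such that:

- it has one infinite leg for each vector of the star, whose direction and tension are given by that vector;
- every node has degree three and is in equilibrium;
- all angles at the nodes exceed $60^\circ$.

The *standard division* of a segment of length at least $100$ has three unit pieces at each end. The rest is cut into as many equal pieces of length at least $1$ as possible.

**Lemma 3.1.** *Let a convex polygon have angles at least $30^\circ$, sides at least $100$, and nonadjacent sides at least $10$ apart. Divide its sides in the standard way. Then the outer normals of the pieces, weighted by length, form a star with a junction. Parallel legs occur in the order of the pieces.*

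*Proof.* We adapt Chew's meshing argument [C]. The division points are at mutual distance at least $1$, except for the two neighbours of a corner of angle $\theta<60^\circ$. Add points of the polygon, each at distance at least $1$ from all previous points, for as long as possible. Take a Delaunay triangulation.

The disc whose diameter is a boundary piece contains no other point. Hence every circumcentre lies in the polygon: a piece separating a triangle from its circumcentre would have that triangle inside its disc. By maximality, all circumradii are less than $1$.

A triangle with an angle of at least $120^\circ$ would therefore have a side shorter than $1$ adjacent to that angle. This side would join the two neighbours of a corner with $\theta<60^\circ$. But angles adjacent to such a side are at most $90^\circ+\theta/2$. So all angles are less than $120^\circ$.

Take the dual Voronoi diagram, with small generic weights to make it trivalent. Give each edge the length of its dual edge as tension. This is the junction. ∎

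For $N\ge3$ we use trees. Label the legs of an abstract trivalent tree by a star. Equilibrium then determines the force on every edge. Call the tree *good* if:

1. all forces are nonzero, and all angles at nodes exceed $60^\circ$;
2. the planes spanned by the forces at the two ends of an internal edge differ, except possibly for a set of pairwise nonadjacent edges, each of which makes obtuse angles with its four neighbours.

Goodness is an open condition. The *roots* are the vectors $\pm e_i\pm e_j$, $i\ne j$.

**Lemma 3.2.** *Let $N\ge3$.*

*(i) A star with a good tree and pairwise distinct directions has a junction.*

*(ii) A star has a good tree if it is obtained from the star of all roots by a small perturbation and the addition of at most two small vectors.*

*(iii) For every unit vector $\nu$ there is a star, called a frame, made of a positive multiple of $\nu$ and of vectors $y$ that span $\mathbb R^N$ and satisfy $y\cdot\nu<0$. It can be chosen so that a star has a good tree whenever it is obtained from the frame by a small perturbation and the addition of small vectors along distinct roots.*

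*Proof.* (i) Draw the tree with the prescribed directions and generic lengths. Two nonadjacent edges can meet only if their directions span all the directions on the path between them. Then all node planes on that path coincide, so the path is a single exceptional edge. In that case the obtuse angles place the two edges on opposite sides of a slab.

For (ii) and (iii) we use two constructions. First, let $a_0,\dots,a_k$ have equal lengths, with each $a_i$, $i\ge1$, at angle $90^\circ$ or $120^\circ$ to $a_0$. Attach legs along a path in the order

$$a_0,\ a_1,-a_1,\ \dots,\ a_k,-a_k,\ -a_0.$$

This tree is good if consecutive planes $\operatorname{span}(a_0,a_i)$ differ. The exceptional edges are those carrying $a_0+a_i$.

Second, a small force with unit direction $y$ can be attached at a new node on a leg $a$. The tree stays good if $|y\cdot a|\le0.4|a|$ and $y$ is outside the plane of the node carrying $a$.

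(ii) Among the three largest numbers $|y\cdot e_i|$, two differ by at most $\frac12$. So some root $a$ has $|y\cdot a|<0.36|a|$. For the two added directions $y,y'$ choose distinct such roots $a,a'$, changing a sign if necessary.

No nonzero quadratic form vanishes on all roots. Hence some root $a_0$ lies outside both $\operatorname{span}(a,y)$ and $\operatorname{span}(a',y')$. A plane through $a_0$ contains at most two further pairs of roots, and at least two planes contain two. So the pairs can be ordered with consecutive planes different. Now apply the two constructions. The required smallness is uniform in $y,y'$ by compactness.

(iii) Take $a_0=\nu$ and pairwise nonparallel unit vectors $a_1,\dots,a_k$ spanning $\nu^\perp$. Choose them so that each root direction $y$ has its own $a_i$, $i\ge2$, with $|y\cdot a_i|<0.3$. Tilt all the $\pm a_i$ slightly towards $-\nu$, and rebalance with the leg $a_0$.

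Then perturb the legs other than $a_0,a_1$ generically, and rebalance with $a_1$. At the node carrying $a_i$, $i\ge2$, two of the forces vary freely. So its plane avoids all roots, and the second construction applies. ∎

### 3.2 The network

Let $\mathcal O=L\Omega$ with $L$ large. Let $h$ be the signed distance to $\partial\mathcal O$, positive inside, and let $\nu=-\nabla h$ near the boundary.

The *lattice* is the unit triangular lattice if $N=2$, and $\{x\in\mathbb Z^N:\sum x_i\text{ even}\}$ if $N\ge3$. Its edges join nearest neighbours. Let $G$ be the symmetry group of the hexagon if $N=2$, and the group of signed permutations if $N\ge3$.

A *network* consists of vertices in $\mathcal O$ and straight edges. An edge either joins two vertices or is a *ray*, which runs from a vertex $x$ to $\partial\mathcal O$ in the direction $\nu(x)$. An oriented edge $e$ has direction $n_e$, length $l_e$ and tension $f_e>0$.

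Each tension is split as $f_e=\sum f_s$ over the *strands* $s$ of $e$. For $N\ge3$ there is one strand. For $N=2$ we use the standard division with a small fixed unit. The vectors $f_sn_e$, with the edges oriented away from a vertex, are its *strand forces*.

A finite graph is *rigid* if every displacement that preserves its edge lengths to first order is an infinitesimal rigid motion.

**Proposition 3.3.** *There is $K$ such that, for all large $L$, there is a network with the following properties.*

**(N1)** *In $\{h>K\}$ it is the lattice with unit tensions. All $l_e,f_e,f_s$ lie in $[1/K,K]$. Adjacent edges make angles at least $1/K$, and other edges are at least $1/K$ apart. Edges other than rays lie in $\{h\ge1/K\}$. Every point of $\mathcal O$ is within $K$ of a vertex, and every boundary point is within $K$ of a ray.*

**(N2)** *The forces at each vertex sum to $O(1/L)$.*

**(N3)** *The vertices in any ball of fixed radius lie in a rigid subgraph whose diameter and rigidity constant are bounded independently of the ball and of $L$.*

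**(N4)** *Every limit, as $L\to\infty$, of the strand forces at a vertex is a star with a junction.*

*Proof for $N=2$.* Call $h-1$ the depth. On bounded sets near the boundary it is affine up to $O(1/L)$. Keep the lattice points of nonnegative depth and the edges between them.

The retained neighbours of a vertex $x$ are consecutive. They include two adjacent ones that are deeper than $x$ by at least $\frac12-o(1)$. Induction on depth gives (N3).

At a boundary edge of the union of the retained triangles, the missing third vertex is shallower than both endpoints. So the outer normal of that edge is within $60^\circ+o(1)$ of $\nu$. The union is therefore locally bounded by a graph of slope at most $2$ over the tangent line. Attach a ray at each of its boundary vertices. The separation properties in (N1) follow.

Let $P_x$ be the set of points of depth at least $\frac17$ that are closer to $x$ than to its retained neighbours. We take the component near $x$ and replace its curved side, if any, by the chord. Centroids of retained triangles have depth at least $\frac1{2\sqrt3}-o(1)$, while missing lattice points have negative depth. Hence $P_x$ is a convex polygon with one side for each edge at $x$, including the ray. Its side lengths are bounded above and below. Its angles are $120^\circ$ at the centroids and lie in $[30^\circ-o(1),150^\circ+o(1)]$ at the chord.

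Take $\sqrt3$ times the side lengths as tensions. Neighbouring polygons give the same value, and interior edges get tension $1$. The polygon closes up, which gives (N2). Lemma 3.1 gives (N4).

*Proof for $N\ge3$.* The Delaunay cells of the lattice are cross-polytopes and half-cubes [CS], and all their two-dimensional faces are triangles. By Whiteley's theorem [W], the graph of a convex polytope in $\mathbb R^N$, $N\ge3$, with triangular two-dimensional faces is rigid. So every finite union of cells connected through facets is rigid.

Each operation below takes place on a set of bounded diameter. There we treat $\nu$ as constant, with an error $O(1/L)$.

Any change of tensions creates forces that do no work on the rigid motions $r$ with $r\cdot\nu\equiv0$. Conversely, consider a rigid patch with rays whose feet affinely span the tangent plane. By duality, any such system of forces on the patch can be *absorbed*, that is, cancelled by changing the tensions of the patch. For a lattice patch of diameter $O(A)$, absorption has norm at most $A^C$. Indeed, chaining the rigid motions of adjacent cells loses only a power of $A$.

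*Step 1: tapering the pressure.* Choose a smooth, compactly supported, $G$-invariant $\psi\ge0$, positive on a large ball, such that $Iu=\sum_x\psi(\cdot-x)u_x$ reproduces affine functions. A mollified and symmetrized tent function will do.

The integral of $\operatorname{div}Iu$ over any part of a Voronoi cell vanishes on rigid motions. It is therefore a bounded combination of nearby edge elongations. For whole cells choose this combination invariantly under translations and $G$. Summing over whole cells then gives the same coefficient on every edge. It is positive, as $u_x=x$ shows.

Normalize this coefficient to $1$ and apply the divergence theorem on $\{h>k\}$. We get a balanced system of possibly signed tensions $f^k$ with these properties:

- Lattice tensions are bounded. They equal $1$ for $h>k+C$ and $0$ for $h<k-C$.
- Ray tensions are multiples of $\int_{h=k}\psi(\cdot-x)$. They lie in $[0,C]$, vanish for $|h(x)-k|>C$, and are at least $c$ for $|h(x)-k|\le2$.

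Let $t$ be small, let $A$ be a large integer, and put $\pi(k)=\min\{1,(1+t)^{k-2A}\}$. Keep the lattice points with $h\ge1$. For a fixed large $k_0$, use the tensions

$$\pi(k_0)f^{k_0}+\sum_{k_0<k\le2A}(\pi(k)-\pi(k-1))f^k.$$

Beyond a depth $C'$ independent of $t$ and $A$, lattice tensions are $\pi(h)(1+O(t))$. Ray tensions are comparable to $t\pi(h)$ for $C'\le h\le2A$. Add a small multiple of $t$ to each ray starting beyond depth $2A$, and absorb it using nearby edges and nearby rays starting at depth at most $2A$. All tensions beyond depth $C'$ are now bounded below.

*Step 2: the outer rim.* Call the vertices with $h\le C'+2$ *hubs*. Reset the tension of every edge between hubs to $\pi(0)$, and remove the rays at hubs.

By compactness, finitely many frames from Lemma 3.2(iii), slightly perturbed, serve all normals $\nu$. At each hub install such a frame, scaled by $M\pi(0)$ with $M$ a large constant. Its outward vector becomes a ray. Each inward vector becomes an edge, called a *link*, to a lattice point of depth close to $A$ in nearly the prescribed direction. These endpoints can be chosen distinct. Each link has at least $cA^N$ candidates, and only $O(A^{N-1})$ other links compete for them.

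Restore equilibrium at each hub by a small relative change of its link tensions. Each of these operations leaves forces only at the deep ends of links. Absorb them in $\{A/2<h<3A/2\}$. The total change in any tension there is at most $A^CM\pi(0)$. For large $A$ this is negligible compared with $t\pi(A/2)$, and so are the link tensions.

All tensions are now positive. Lemma 3.2(iii) gives good trees at the hubs, and Lemma 3.2(ii) gives them elsewhere. The links tie each hub rigidly to the lattice, so (N3) holds.

*Step 3: general position.* Slightly move all vertices in a bounded layer containing the rays and links. Do this in boundedly many rounds, moving mutually distant vertices in each round.

Place each vertex a definite distance away from all affine subspaces of dimension at most two that are determined by $\nu$ and by nearby vertices already in final position. This is possible because $N\ge3$. Absorb the resulting small forces locally. Positivity, rigidity and good trees persist.

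If two edges crossed or overlapped, the endpoint moved last would lie in one of the avoided subspaces. Edges with no moved endpoint are lattice edges, which do not cross. Compactness makes the separation uniform. Lemma 3.2(i) gives (N4). ∎

## 4. Linear elasticity of the network

For a displacement $u$ of the vertices put $D_eu=u_{e_+}-u_{e_-}$. For a ray at $x$ put $D_eu=-(\nu(x)\cdot u_x)\nu(x)$. Define

$$a(u,\varphi)=\sum_e\frac{f_e}{l_e}(n_e\cdot D_eu)(n_e\cdot D_e\varphi),\qquad\|u\|^2=\sum_e|D_eu|^2+L^{-2}\sum_x|u_x|^2.$$

Write $|\cdot|_2$ for the Euclidean norm on vertices or edges. Write $[u]_{x,R}$ for $R^{-N/2}$ times the norm $\|u\|$ restricted to $B(x,R)$. Let $\Pi$ be the Euclidean projection onto the infinitesimal rigid motions tangent to $\partial\mathcal O$. This space may be trivial.

By (N3), graph distance is comparable to Euclidean distance. Interpolation therefore transfers the Poincaré and trace inequalities to the network. In particular,

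$$\sum_xe^{-h(x)}|\varphi_x|\le C\sum_e|D_e\varphi|+\frac CL\sum_x|\varphi_x|\le CR^{N/2}\|\varphi\| \tag{6}$$

if $\varphi$ is supported in a ball of radius $R\ge1$.

**Lemma 4.1.** *We have $\|u\|^2\le C\big(a(u,u)+L^{-2}|\Pi u|_2^2\big)$. If $u$ is supported in a ball of radius $cL$, then $\|u\|^2\le Ca(u,u)$. On the infinite lattice, $|Du|_2^2\le Ca(u,u)$ for finitely supported $u$.*

*Proof.* By (N3), near each vertex $u$ differs from a rigid motion by at most a constant times the nearby elongations. Glue these rigid motions by a partition of unity. The resulting field $\tilde u$ satisfies

$$\int|\nabla^{\rm sym}\tilde u|^2\le Ca(u,u),\qquad|Du|_2^2\le C\int|\nabla\tilde u|^2+Ca(u,u).$$

Korn's first inequality gives the last claim. Korn's second inequality gives $\|u\|^2\le C(a(u,u)+L^{-2}|u|_2^2)$, and the second claim follows from Poincaré's inequality.

If the first claim failed as $L\to\infty$, the rescaled and normalized fields would converge in $H^1(\Omega)$ to a nonzero rigid motion. The ray terms make it tangent to $\partial\Omega$. The term with $\Pi$ then forces it to vanish, a contradiction. ∎

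**Lemma 4.2.** *There is $C_0$ such that for every $k\ge16$ there is $R_*$ with the following property. If $R_*\le R\le L/R_*$ and $a(u,\varphi)=0$ for all $\varphi$ supported in $B(x,R)$, then $[u]_{x,R/k}\le C_0[u]_{x,R}$.*

*Proof.* We use the compactness method of [AL]. Take a sequence with $R\to\infty$, $R/L\to0$ and $[u]_{x,R}=1$. It suffices to bound $[u]_{x,R/k}$ along a subsequence, independently of $k$.

Let $b$ be the mean of $u$ on $B(x,R/2)$, so $|b|\le CL$. If $h(x)>R$, put $t=b$. Otherwise put $t(y)=b-(b\cdot\nu(y))\nu(y)$. In this second case the ray terms and the trace inequality give $|b\cdot\nu|\le CR$. In both cases $|Dt|\le C$ on $B(x,R/2)$, and $Dt=0$ on the rays there.

The interpolants of $R^{-1}(u-t)(x+R\,\cdot)$ are bounded in $H^1$. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a field $V$, defined on $B_{1/2}$ or its intersection with a half-space. The ray terms give $V\cdot\nu=0$ on the limiting plane. The fields $R^{-1}(t(x+R\,\cdot)-t(x))$ converge to a linear map $t_\infty$ with $|t_\infty|\le C$.

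The edges in $\{h\le K\}$ contribute $O(R^{-1/2})$ to the rescaled weak equation. A test field tangent to the plane is approximated by projecting its tangential part along $\nu(y)$, as we did for $t$. So for all such test fields $\zeta$,

$$\int\sum_n\big(n\cdot\partial_n(V+t_\infty)\big)(n\cdot\partial_n\zeta)=0,$$

where $n$ runs over the lattice directions. The matrices $n\otimes n$ span the symmetric matrices. This is therefore a coercive constant-coefficient elasticity system with a slip condition. Difference quotients give $|\nabla V|\le C$ on $B_{1/4}$.

Put $r=R/k$ and $t'=t+RV(0)$. If $B(x,3r)$ meets the boundary, project $V(0)$ along $\nu(y)$ in this formula; in that case $V(0)\cdot\nu=O(1/k)$. Then $|Dt'|\le C$, and the mean of $|u-t'|^2$ on $B(x,2r)$ is eventually at most $Cr^2$. Test the equation with $\chi^2(u-t')$, for a cutoff $\chi$ at scale $r$. Lemma 4.1 gives $[u]_{x,r}\le C$. ∎

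## 5. Placing spikes on the network

Put $\Lambda=\ell^3$ and $L=(\varepsilon\Lambda)^{-1}$, so that $\Omega_\varepsilon=\Lambda\mathcal O$. By Lemma 2.2, $P^{-1}(F)=\rho(|F|)F/|F|$, where $\rho(f)=\ell-\log f+o(1)$ in $C^1$ on compact sets.

### 5.1 Junctions of spikes

The bounded edges of a junction carry no nonzero self-stress, that is, no signed tensions in equilibrium by themselves. Indeed, at each node a self-stress is a multiple of the given tensions. So no node in its support can be an extreme point of that support.

Fix one node, called the *base*, at the origin. Consider the following equations for the positions and tensions:

$$|y_i-y_j|=\lambda_{ij},\qquad\sum_jt_{ij}\frac{y_j-y_i}{|y_j-y_i|}+(\text{external force at }i)=0\quad(i\ne\text{base}). \tag{7}$$

Their linearization is invertible. For an element $(\dot y,\dot t)$ of the kernel, pairing with $\dot y$ gives $\sum t_{ij}|\dot y_i-\dot y_j|^2/\lambda_{ij}=0$. So $\dot y=0$, and $\dot t$ is a self-stress. The same argument applies after subdividing edges.

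We may therefore perturb the lengths to rational numbers. Dilate until the lengths are integers and nonadjacent edges are at least $4$ apart. Then subdivide the bounded edges into unit bonds.

Setting $\lambda_{ij}=\rho(t_{ij})/\ell$ is a $C^1$-small perturbation of (7). Hence, for leg forces near the given ones and small additional loads, there are locally unique points $\ell y_i$ in equilibrium, except at the base, under the bond law $P$. These points and their derivatives with respect to the forces are $O(\ell)$.

By (N4) and compactness, finitely many such junctions serve all vertices. Fix a choice at each vertex with $h\le K+2$. At the other vertices allow any $G$-image of one fixed junction. Call an edge *regular* if both its endpoints have $h>K+2$.

A *decoration* $\omega$ chooses one of the allowed junctions at each vertex and a bit for each edge. For a strand $s$ of $e$, let $m_s$ be the least integer above $\Lambda l_e/\rho(f_s)$ whose parity is the bit of $e$. Thus $m_s\asymp\ell^2$.

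The strand will be a chain of $m_s$ bonds joining corresponding legs of two junctions. For a ray it ends with one more bond, to the mirror image of its last spike. In that case we add $\frac12$ to $m_s$.

Assign each spike $i$ to a vertex of its junction or edge, and let $h_i$ be the value of $h$ there. For a set $Y$ of spikes, let $Y^*$ consist of the mirror images in $\partial\Omega_\varepsilon$ of those with $h_i\le L^{1/4}$. From now on, $\mathfrak F_i$ and $E_{ij}$ refer to $Y\cup Y^*$.

### 5.2 Eliminating all spikes except the bases

Put the base of the junction at $x$ at the point $\Lambda X_x$. Define the scaled strains

$$z_e=\ell(X_{e_+}-X_{e_-}-l_en_e),\qquad z_e=\ell\big(h(X_x)\nu(X_x)-l_en_e\big)\ \text{ for a ray at }x.$$

We also allow small extra forces $b_i$ on the spikes. Assume

$$|X_x-x|\le L^{3/4}/\ell,\qquad|z_e|\le2\kappa,\qquad|b_i|\le L^{-1/2}e^{-h_i}. \tag{8}$$

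**Lemma 5.1.** *There is a configuration $Y$ with these bases, continuous in $(X,b)$, such that $Y\cup Y^*$ is admissible and $\mathfrak F_i=b_i$ at every other spike of $Y$. Writing $x$ also for the base at $x$, we have for all $\varphi$*

$$\sum_x(\mathfrak F_x-b_x)\cdot\varphi_x=\sum_e\Big(\frac{f_e}{l_e}(n_e\cdot z_e)n_e-\tau^Y_e\Big)\cdot D_e\varphi+\sum_xk_x\cdot\varphi_x. \tag{9}$$

*Here $|\tau_e^Y|\le C\kappa^2$ and $|k_x|\le C\ell^{-1}L^{-1/4}e^{-h(x)}$. Replacing $b$ by $0$ changes $\tau^Y$ by at most $C_\ell L^{-1/2}$.*

*Proof.* First replace $\sum_jE_{ij}-b_i$, at the spikes other than bases, by given loads $w_i$ with $|w_i|\le\ell^{-10}$. Let $F_s$ be the mean of the first and last bond forces of a strand. For a ray, let it be the force in the bond to the mirror image. We look for $F_s$ with $|F_s-f_sn_e|\le C\kappa$.

Equilibrium determines all bond forces of the strand, and they equal $F_s+O(\ell^2|w|_\infty)$. Section 5.1 then determines the junctions. The strand fits between its ends exactly when

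$$F_s=P\Big(\frac{\Lambda(l_en_e+z_e/\ell)+A_s(F,w)}{m_s}\Big). \tag{10}$$

The term $A_s$ collects the offsets within the junctions and the effect of the loads. For a ray, (10) says that the midpoint of the last bond lies on the boundary and that this bond is normal there.

The term $A_s$ is $O(\ell)$ and involves only adjacent strands and junctions. Its Lipschitz constants are $O(\ell)$ in $F$ and $O(\ell^5)$ in $w$. So (10) is a contraction in $F$ with constant $O(1/\ell)$. As $\ell\to\infty$, its right side equals

$$f_s\,e^{-n_e\cdot z_e/l_e}\,n_e+o(1). \tag{11}$$

On regular edges this holds in $C^1$ with respect to $z_e$.

The chains have directions $n_e+o(1)$ and are straight up to $o(1)$. Parallel strands are ordered and separated at both ends, hence along their whole length. With (N1) and the angle condition, this makes $Y\cup Y^*$ admissible for some fixed $\beta$ and $K_0$.

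The positions are $\ell^C$-Lipschitz in $w$. By (3), the map $w_i\mapsto\sum_jE_{ij}-b_i$ is then a contraction. Its fixed point gives $Y$, with Lipschitz dependence on $b$.

To prove (9), extend $\varphi$ to the spikes. Give it the value $\varphi_x$ on the junction and the rays at $x$, and the mean of the two endpoint values on other chains. Multiply (2) by $\varphi_i$ and sum over $Y$. There are three contributions.

*Bonds.* They give $-\sum_e(\sum_sF_s)\cdot D_e\varphi$, plus the tangential parts of the ray forces. By (8), these parts are $O(\ell^{-1}L^{-1/4})$.

*Errors within $Y$.* They give $\sum_{i<j}E_{ij}\cdot(\varphi_i-\varphi_j)$. Write each difference of vertex values as a sum along a path of comparable length. When all shortest lattice paths are regular, use their average.

*Errors involving $Y^*$.* Compare $Y\cup Y^*$ with its reflection in the tangent plane nearest to $q_i$. At distance $r$ from the point of tangency, corresponding points differ by $O(\varepsilon r^2)$. Let $S$ be the linear part of the reflection. Lemma 2.2 gives $E_{ji^*}=-SE_{ij^*}+O(C_\ell\,\varepsilon\,e^{-c|q_i-q_j^*|})$. Up to terms allowed in $k$, the contribution is therefore $\frac12\sum E_{ij^*}\cdot(\varphi_i-S\varphi_j)$. Now

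$$\varphi_i-S\varphi_j=\varphi_i-\varphi_j+2(\nu\cdot\varphi_j)\nu.$$

This is a combination of values of $D\varphi$ along paths and on a nearby ray, up to another term allowed in $k$.

The two kinds of errors thus give $-\sum_eG_e\cdot D_e\varphi$ with $|G_e|\le e^{-\gamma\ell}$. Define

$$\tau_e^Y=\sum_sF_s+G_e-f_en_e+\frac{f_e}{l_e}(n_e\cdot z_e)n_e.$$

By (11) this is $O(\kappa^2)$. By (N2) and (8), the sums $\sum f_en_e\cdot D_e\varphi$ and $\sum b_i\cdot\varphi_i$ can be included in $k$. ∎

### 5.3 A stress law on the infinite lattice

The *label* of an edge consists of its bit and the junctions at its ends. A *state* assigns to each lattice edge either a label and a vector $z_e$, or a blank. A configuration from Lemma 5.1 has a state $(\omega,z)$, in which all nonregular edges are blank.

For two states put $\Delta_e=\sup_{e'}\exp(-|e-e'|)\,\Delta(e')$, where distances are measured between midpoints. Here $\Delta(e')=\min(\kappa,|z_{e'}-z'_{e'}|)$ if both states have the same label at $e'$. Otherwise, and in particular if either is blank, we call $e'$ *bad* and put $\Delta(e')=\kappa$.

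Let $\Gamma$ be the group generated by $G$ and the lattice translations.

**Lemma 5.2.** *With $\eta=C\kappa$ and $\delta=\eta\kappa$, there is a $\Gamma$-equivariant map from states to edge fields $\tau$ such that*

$$|\tau_e|\le\delta,\qquad|\tau_e-\tau_e'|\le\eta\Delta_e. \tag{12}$$

*Edges that are blank in both states may be omitted from $\Delta_e$ in (12). For configurations with $b=0$, and for regular $e$,*

$$|\tau^Y_e-\tau_e(\omega,z)|\le C\delta e^{-h(e)}. \tag{13}$$

*Proof.* Call the configurations with $b=0$, and their $\Gamma$-images, *samples*. We first show that two samples regular at $e$ satisfy

$$|\tau_e^Y-\tau_e^{Y'}|\le C'\kappa\Delta_e. \tag{14}$$

This is trivial if $e$ is within a fixed distance of a bad edge.

Let $M$ be the supremum of $\exp(-|e-e'|)(|F-F'|+\ell^{10}|w-w'|)$ over the strands and spikes of all edges $e'$ that are not bad. Edges near bad edges contribute at most $C\Delta_e$.

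At any other edge $e'$, translate the samples so that a given spike coincides. They are then $(t,s)$-close at that spike, with

$$t=\ell^C\exp(|e-e'|)(M+\Delta_e),\qquad s=c\Lambda\operatorname{dist}(e',\text{bad edges}).$$

Also $e^{-\gamma s}\le\exp(|e-e'|)\Delta_e/\kappa$. So Lemma 2.2 bounds the weighted differences of $w$, and of the fields $G_{e'}$, by $e^{-\gamma\ell/2}(M+\Delta_e)$. Equation (10) now gives $M\le C\Delta_e+o(1)M$. Then (10) and (11) give (14), because the linear part in $z_e$ has been subtracted in $\tau^Y_e$.

Now use McShane's extension formula in each component:

$$\tau_e(\text{state})=\inf_Y\big\{\tau_e^Y+C'\kappa\,\Delta_e(\text{state},Y)\big\}.$$

The infimum runs over the samples regular at $e$. The triangle inequality gives (12), and (14) gives (13). The formula is translation invariant. Average it over $G$ and over reversal of the orientation of $e$. This preserves the estimates, since the set of samples is $\Gamma$-invariant. ∎

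## 6. Exponentially many patterns with bounded strain

### 6.1 Selecting the patterns

Let $R_0$ be a large multiple of $|G|$, depending only on $N$, and put $R_j=R_0^{j+1}$. The *tiles of level $j$* are the cubes of the grid $R_j\mathbb Z^N$ if $N\ge3$. If $N=2$ they are the triangles of the lattice dilated by $R_j$. A tile of level $j+1$ has $R_0^N$ children.

Let $E(Q)$ be the set of edges with an endpoint in the interior of $Q$. These sets are disjoint for distinct tiles of one level.

A decoration of $Q$ labels the edges joining interior vertices and leaves all other edges blank. By Lemma 4.1, (12) and the contraction principle, there is a unique $u_Q$ supported in the interior of $Q$ such that

$$a(u_Q,\varphi)=\sum\tau_Q\cdot D\varphi\quad\text{for all such }\varphi,\qquad\tau_Q:=\tau(\omega|_Q,Du_Q)\,\mathbf 1_{E(Q)}.$$

Let $\mu_Q$ be the translation-invariant edge field obtained by averaging $\tau_Q$ over the edges of each direction in $E(Q)$.

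Translation-invariant edge fields form a space of fixed finite dimension, on which $-I$ acts trivially. Its $G$-invariant elements are the multiples of $(n_e)$. This holds because $G$ is transitive on directions, and the stabilizer of a direction fixes only its line.

We define families $\mathcal A_j$ of decorations of a standard tile of level $j$.

1. At level $0$, start with all choices of bits, with fixed junctions.
2. At level $j+1$, start with all independent choices of elements of $\mathcal A_j$ in the children. Place them by fixed elements of $\Gamma$ whose linear parts are equidistributed in $G/\{\pm I\}$. Complete the decoration along the walls in a fixed way.
3. At each level $j$, use the pigeonhole principle to keep a fraction at least $(CR_j)^{-C}$ of these decorations, all with $|\mu_Q-\mu_j|\le\delta/R_j$ for a common value $\mu_j$.

Step 3 lowers $R_j^{-N}\log\#\mathcal A_j$ by at most $CR_j^{-N}\log R_j$, with $C$ independent of $R_0$. The sum of these losses is small when $R_0$ is large. Therefore

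$$\#\mathcal A_j\ge\exp(cR_j^N). \tag{15}$$

Distinct members of $\mathcal A_j$ have distinct bits. Let $\bar\mu_j$ be the $G$-average of $\mu_j$, and put

$$\mathcal R_Q(\varphi)=a(u_Q,\varphi)-\sum_{E(Q)}(\tau_Q-\bar\mu_j)\cdot D\varphi.$$

**Lemma 6.1.** *Let $Q$ carry a $\Gamma$-image of a member of $\mathcal A_j$. Then for all $\varphi$,*

$$|\mathcal R_Q(\varphi)|\le C\delta R_j^{N/2-1/4}|D\varphi|_{2,E(Q)},\qquad\Big|D\Big(u_Q-\sum_{Q'}u_{Q'}\Big)\Big|_2\le C\delta R_j^{N/2-1/4},$$

*where $Q'$ runs over the children of $Q$, if any. Moreover $|\bar\mu_j-\bar\mu_\infty|\le C\delta R_j^{-1/4}$ for some multiple $\bar\mu_\infty$ of $(n_e)$.*

*Proof.* Put

$$s_j=\delta R_j^{-1/2}+\max_{\mathcal A_j}R_j^{-N/2}\Big|\tau_Q-\sum_{Q'}\tau_{Q'}\Big|_2.$$

By equidistribution, $|\mu_Q-\bar\mu_{j-1}|\le Cs_j$. Averaging over $G$ gives $|\bar\mu_j-\bar\mu_{j-1}|\le Cs_j$, and hence $|\mu_Q-\bar\mu_j|\le Cs_j$.

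Consequently the field

$$\zeta_Q=(\tau_Q-\mu_Q)\mathbf 1_{E(Q)}-\sum_{Q'}(\tau_{Q'}-\mu_{Q'})\mathbf 1_{E(Q')}$$

satisfies $|\zeta_Q|_2\le C(s_j+s_{j-1})R_j^{N/2}$, where $s_{-1}=0$. Its sum over the edges of each direction is zero. On $E(Q)$, the field $\tau_Q-\mu_Q$ is the sum of the fields $\zeta$ of all subtiles of $Q$, including $Q$ itself.

The functional $\mathcal R_Q$ vanishes on functions supported in the interior of $Q$. So we may replace $\varphi$ inside $Q$ by its $a$-harmonic extension. By Lemma 4.1 this multiplies $|D\varphi|_2$ by at most $C$; all norms here are taken on $E(Q)$. After the replacement, $a(u_Q,\varphi)=0$.

Consider the subtiles of level $i$. Those within $CR_i$ of $\partial Q$ fill a fraction $O(R_i/R_j)$ of $Q$. By Cauchy–Schwarz, their fields $\zeta$ contribute at most

$$C(s_i+s_{i-1})(R_i/R_j)^{1/2}R_j^{N/2}|D\varphi|_2. \tag{16}$$

On each of the other subtiles we may subtract from $D\varphi$ a constant for each direction. Lattice differences of $\varphi$ are again harmonic. So Caccioppoli's inequality bounds the norm of the second differences of $\varphi$, on the layer at distance about $r$ from $\partial Q$, by $Cr^{-1}|D\varphi|_2$. By Poincaré's inequality, that layer contributes at most

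$$C(s_i+s_{i-1})\,(r/R_j)^{1/2}\,(R_i/r)\,R_j^{N/2}|D\varphi|_2.$$

The sum over dyadic $r\ge R_i$ is again bounded by (16). Thus

$$|\mathcal R_Q(\varphi)|\le CS_jR_j^{N/2}|D\varphi|_2,\qquad S_j:=\sum_{i\le j}s_i(R_i/R_j)^{1/2}. \tag{17}$$

Now let $Q$ have level $j+1$. Put $y=u_Q-\sum u_{Q'}$ and $e_{j+1}=\max R_{j+1}^{-N/2}|Dy|_2$. Test the equation for $u_Q$ with $y$. The sum of $\bar\mu_j\cdot Dy$ over all edges is zero, and the edges in the walls of the children form a fraction $O(1/R_j)$. So (17) and (12) give, respectively,

$$e_{j+1}\le C(s_{j+1}+S_j),\qquad s_{j+1}\le C\eta\,e_{j+1}+C\delta R_j^{-1/2}.$$

For small $\eta$ it follows that $s_{j+1}\le C\eta S_j+C\delta R_j^{-1/2}$. Since $s_0\le C\delta$, induction gives $s_j+S_j+e_j\le C\delta R_j^{-1/4}$. ∎

### 6.2 The uniform strain bound

Call a decoration of the network *good* if each maximal tile contained in $\{h>K+4\}$ carries the image of a member of the corresponding family $\mathcal A_j$. The placements, and the decoration elsewhere, are fixed once and for all. These tiles cover $\mathcal O$ up to volume $O(L^{N-1})$. By (15) there are at least $\exp(cL^N)$ good decorations, all with different bits.

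For a linear functional $\xi$, let $\|\xi\|_*$ be the least constant such that

$$|\xi(\varphi)|\le\|\xi\|_*\,R^{N/2-1/4}\|\varphi\|$$

whenever $\varphi$ is supported in a ball of radius $R\ge1$.

**Proposition 6.2.** *Let $\omega$ be good. The equation*

$$a(u,\varphi)+L^{-2}\langle\Pi u,\varphi\rangle=\sum_{e\ \rm regular}\tau_e(\omega,Du)\cdot D_e\varphi+\xi(\varphi)\quad\text{for all }\varphi \tag{18}$$

*has a unique solution, which depends continuously on $\xi$. With $\delta'=\delta+\|\xi\|_*$, it satisfies*

$$|Du|_\infty\le C\delta',\qquad|u|_\infty\le C\delta'L^{3/4}.$$

*Proof.* Existence, uniqueness and continuity follow from Lemma 4.1, (12) and the contraction principle.

*Approximate solutions.* Let $u_j$ be the sum of the $u_Q$ over the tiles that are maximal among those of level at most $j$ in $\{h>K+4\}$. Those of level $i<j$ lie within $CR_i$ of the boundary. So they fill a fraction $O(R_i/R_j)$ of any ball of radius $R_j$.

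We claim that, for $\varphi$ supported in such a ball,

$$\Big|a(u_j,\varphi)-\sum_{\rm regular}\tau(\omega,Du_j)\cdot D\varphi\Big|\le C\delta R_j^{N/2-1/4}\|\varphi\|. \tag{19}$$

On a tile of level $i$ there are four errors: the functional $\mathcal R_Q$, the difference $\bar\mu_i-\bar\mu_\infty$, the difference $\tau_Q-\tau(\omega,Du_j)$, and the wall edges. By Lemma 6.1 and (12), each has mean square at most $C\delta^2R_i^{-1/2}$. The uncovered boundary layer is estimated like a layer of tiles of level $0$. Moreover

$$\sum_{i\le j}R_i^{-1/2}\,R_i/R_j\le CR_j^{-1/2}.$$

What remains is an $O(\delta)$ multiple of $\sum_ef_en_e\cdot D_e\varphi$, which is negligible by (N2) and (6). This proves (19) for $R_j\le CL$.

By Lemma 6.1 and Poincaré's inequality, on every ball of radius $R_j$,

$$R_j^{-N/2}\big(|D(u_{j+1}-u_j)|_2+R_j^{-1}|u_{j+1}-u_j|_2\big)\le C\delta R_j^{-1/4}. \tag{20}$$

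*The largest scale.* Put $H_j=\sup_x[u-u_j]_{x,R_j}$. Let $J$ be the first level with $R_J>\operatorname{diam}\mathcal O$. Summing (20) gives $|u_J|_2\le C\delta L^{N/2+3/4}$. Subtract (19) from (18) and test with $u-u_J$. Lemma 4.1 gives $H_J\le C\delta'L^{-1/4}$.

In particular $|\Pi u|_\infty\le C\delta'L^{3/4}$. The term with $\Pi$ in (18) therefore has $\|\cdot\|_*$-norm at most $C\delta'$, and we include it in $\xi$.

*Descent.* Fix $n$ with $R_0^{n/4}\ge2(C_0+1)$. On a ball of radius $R_{j+n}$, split $u-u_{j+n}$ into an $a$-harmonic part and a part supported in the ball. By Lemma 4.1, (12) and (19), the second part has averaged norm at most $C\eta H_{j+n}+C\delta'R_{j+n}^{-1/4}$. Applying Lemma 4.2 to the first part and using (20), we get

$$H_j\le(C_0+C_n\eta)H_{j+n}+C_n\delta'R_j^{-1/4}$$

whenever $R_*\le R_{j+n}\le L/R_*$. Choose $\kappa$ so small that $C_n\eta\le1$. Then

$$R_j^{1/4}H_j\le\tfrac12R_{j+n}^{1/4}H_{j+n}+C\delta'.$$

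For the boundedly many remaining levels use $H_j\le CH_{j+1}+C\delta R_j^{-1/4}$. Hence $H_j\le C\delta'R_j^{-1/4}$ for all $j\le J$.

The case $j=0$ bounds $Du$. The means of $u-u_j$ on $B(x,R_j)$ change by at most $C\delta'R_j^{3/4}$ from one level to the next. Summing over $j$ bounds $u$. ∎

## 7. Proof of Theorem 1

**Step 1: the positions of the bases.** Fix a good decoration. Let $b$ satisfy (8), and let $\|\xi\|_*\le C_1\delta$, with $C_1$ to be chosen independently of $\kappa$. Let $u$ solve (18). Since $\delta=C\kappa^2$, for small $\kappa$ we have $|Du|\le\kappa$ and $|u|\le\kappa L^{3/4}$.

Put $\hat x=x+u_x/\ell$ and

$$X_x=\hat x+\zeta\big(h(x)/L\big)\,\big(h(\hat x)-h(x)+\nu(x)\cdot u_x/\ell\big)\,\nu(\hat x).$$

Here $\zeta$ is a fixed cutoff with small support, equal to $1$ near $0$. At vertices with rays, $h(X_x)=h(x)-\nu(x)\cdot u_x/\ell$ exactly.

The correction $X_x-\hat x$ is $L$ times a smooth function of $(x/L,\,u_x/(\ell L))$ that vanishes to second order in its second argument. So (8) holds, and

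$$z_e=D_eu+O(\ell^{-1}L^{-1/4}). \tag{21}$$

For rays, (21) holds for the component along $n_e$, which is the only one appearing explicitly in (9).

Let $Y$ be given by Lemma 5.1. Define a new functional $\xi'$ by

$$\sum_x(\mathfrak F_x-b_x)\cdot\varphi_x=a(u,\varphi)-\sum_{\rm regular}\tau(\omega,Du)\cdot D\varphi-\xi'(\varphi). \tag{22}$$

By (9), (12), (13) and (21), $\xi'$ consists of the forces $-k_x$ and of an edge field bounded by

$$C\delta e^{-h}+C\ell^{-1}L^{-1/4}+C_\ell L^{-1/2}.$$

With (6), this gives $\|\xi'\|_*\le C\delta+C/\ell+C_\ell L^{-1/4}$, where $C$ does not depend on $C_1$. Take $C_1=C+1$. For large $\ell$ and small $\varepsilon$ we get $\|\xi'\|_*\le C_1\delta$.

**Step 2: the boundary condition.** Let $(v^*,c)$ be the solution of Lemma 2.2 for $Y\cup Y^*$. At any point of $\partial\Omega_\varepsilon$, this set is $(C\varepsilon,L^{1/4})$-close to its reflection in the tangent plane. Hence $|\partial_\nu v^*|\le C\varepsilon$.

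Apply Lemma 2.1 and the contraction principle with the weight $\varpi=e^{-\operatorname{dist}(\cdot,\partial\Omega_\varepsilon)/2}$. We obtain a solution of

$$\Delta v-v+g(v)=\sum_{i\in Y}c_i'\cdot Z_i\ \text{ in }\Omega_\varepsilon,\qquad\partial_\nu v=0, \tag{23}$$

with $|v-v^*|\le C\varepsilon\varpi$ and $|c_i'-c_i|\le C\varepsilon\varpi(q_i)$. Put

$$\mathfrak F_i'=-\Psi(\ell)^{-1}\int(c_i'\cdot Z_i)\nabla v^*,\qquad b_i'=\mathfrak F_i-\mathfrak F_i'.$$

Then $|b_i'|\le C_\ell L^{-1}e^{-h_i}$, so $b'$ satisfies (8).

The map $(\xi,b)\mapsto(\xi',b')$ is thus a continuous self-map of a finite-dimensional compact convex set. By Brouwer's theorem it has a fixed point. At that point $\mathfrak F_i'=\mathfrak F_i-b_i$. So $c_i'=0$ except at the bases, where (18) and (22) give

$$\mathfrak F_x'=-L^{-2}r(x),\qquad r:=\Pi u.$$

**Step 3: the remaining multipliers vanish.** The field $r(\cdot/\Lambda)$ is an infinitesimal rigid motion tangent to $\partial\Omega_\varepsilon$. Multiply (23) by $r(\cdot/\Lambda)\cdot\nabla v$ and integrate. The left side vanishes.

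On the support of $Z_x$ we have $r(\cdot/\Lambda)=r(x)+O(L^{-1/4}|r|_\infty)$ and $\nabla v=\nabla v^*+O(\varepsilon)$. Therefore

$$\sum_x|r(x)|^2\le CL^{N-1/4}|r|_\infty^2.$$

Since $r$ is affine, the left side is at least $cL^N|r|_\infty^2$. Hence $r=0$, and all the $c_i'$ vanish.

By the maximum principle $v>0$. So each good decoration yields a solution of (1). After rescaling, it satisfies $\|v-\sum_{i\in Y}U_i\|_\infty\le\frac1{10}$.

**Step 4: counting.** Suppose two of these solutions satisfy $\|v-v'\circ\Theta\|_\infty<\frac12$. Since $U(0)>1$, the sets $Y$ and $\Theta^{-1}Y'$ correspond bijectively, with displacements bounded independently of $\ell$. For large $\ell$ this bijection preserves bonds.

The bond graph determines the junctions, as the clusters of spikes of degree three. It also determines the number of bonds in each strand. Once we know which cluster belongs to one fixed vertex, the positions of the clusters identify its neighbours, and then all vertices. The parities of the strands then give all the bits.

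Thus, given $v$, the decoration of $v'$ is determined by one cluster and by $\Theta$ up to an error $\varepsilon$. There are at most $\varepsilon^{-C}$ possibilities. Greedy selection gives

$$\mathcal N_{1/2}(\varepsilon)\ge\varepsilon^C\exp(cL^N)\ge\exp(c'\varepsilon^{-N}),$$

because $L=\ell^{-3}\varepsilon^{-1}$ and $\ell$ is fixed.

For the upper bound, [LNT] and elliptic estimates show that all rescaled solutions are uniformly bounded in $C^1(\overline{\Omega_\varepsilon})$. Such a function is determined to within less than $\alpha$ by its values, rounded to multiples of $\alpha/4$, on a net of $C_\alpha\varepsilon^{-N}$ points. ∎

**Proof of Corollary 2.** Fix any $\Omega$, and let $M$ be the bound from [LNT]. Let $H(R)$ be the largest size of a $\frac18$-separated family as in the statement.

Consider a cube of side $R$ that is far enough from $\partial\Omega_\varepsilon$. By compactness, on this cube every rescaled solution of (1) is within $\frac1{16}$ of an entire solution with values in $[0,M]$. The restrictions to the cube therefore fall into $H(R)$ classes of diameter less than $\frac12$. The remaining boundary zone needs only $\exp(C_R\varepsilon^{1-N})$ classes. Theorem 1 gives

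$$c\,\varepsilon^{-N}\le|\Omega|\,\varepsilon^{-N}R^{-N}\log H(R)+C_R\,\varepsilon^{1-N}.$$

Letting $\varepsilon\to0$ proves the claim. ∎
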